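# Quasilinear plasma theory as a limit of the self-consistent beam–plasma system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the quasilinear equations of Vedenov–Velikhov–Sagdeev and Drummond–Pines from the nonlinear dynamics of a weak, weakly collisional electron beam in a cold one-dimensional plasma. The electric field solves the Poisson equation; there is no forcing, randomness or truncation of modes. The initial state is a homogeneous beam together with a Langmuir wave packet in a large periodic box. Convergence holds with a rate on every interval of kinetic time, for stable and unstable beams. When the collision rate is made negligible compared with the growth rate, we obtain the collisionless quasilinear system and the saturation of the bump-on-tail instability in a plateau.

## 1. Introduction

### 1.1 The problem and previous results

Flandoli and Luo [FL] ask whether the electrostatic fluctuations of a plasma produce diffusion in velocity. They replace the fluctuating field by a prescribed white noise and obtain a constant diffusion coefficient. In a plasma, however, the fluctuations are generated by the particles and evolve with them. The prediction for this self-consistent problem is quasilinear theory [VVS, DP]. For a beam in a cold one-dimensional plasma it reads

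$$\partial_\tau F=\partial_v\big((\kappa+D)\partial_vF\big),\qquad \partial_\tau D=\pi v^2D\,\partial_vF. \tag{QL}$$

Here $F$ is the velocity distribution, $D$ is proportional to the wave spectrum at the resonant wavenumber $1/v$, and $\kappa\ge0$ represents collisions. The classical system has $\kappa=0$. Its validity has long been debated [ALP, LP]. The best rigorous results I know of are the following.

* For **prescribed random fields**, velocity diffusion is proved in [KP, PV, EP, BB, FL]. The wave equation in (QL) does not arise there.
* For **self-consistent fields**, Bardos and Besse [BB] prove that the limiting diffusion vanishes under a time-compactness hypothesis. They derive a nonzero diffusion formally and leave its justification open.
* **Nonlinear Landau damping** [MV], including its weakly collisional versions [B, BZZ], concerns solutions that stay close to a stable equilibrium.
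* For **(QL) itself** with $\kappa=0$, Huang and Gamba [HG] construct global weak solutions and prove convergence to a plateau. They do not derive the system.

To my knowledge, Theorem 1 is the first derivation of (QL) from a self-consistent nonlinear plasma model.

### 1.2 Results

On $\mathbb T_L=\mathbb R/L\mathbb Z$, consider a cold electron fluid $(n_c,u)$, a beam $f$ of relative density $\eta$, and a fixed neutralizing background:

$$\begin{aligned}&\partial_tn_c+\partial_x(n_cu)=0,\qquad \partial_tu+u\partial_xu=E,\\
&\partial_tf+v\partial_xf+E\partial_vf=\nu\partial_v^2f,\\
&\partial_xE=n_c-1+\eta(\rho[f]-1),\qquad \textstyle\int E\,dx=0,\end{aligned}\tag{1.1}$$

where $\rho[f]=\int f\,dv$. The kinetic equation is the limit equation of [FL] for motion along the magnetic field. Fix $\kappa>0$ and $\beta\in(\frac13,\frac12)$, and set

$$\nu=\kappa\eta,\qquad L=\eta^{-\beta},\qquad a=(\eta L)^{1/2}.$$

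Write $\hat q(k)=\int e^{-iky}q\,dy$ and $q^L=\sum_{j\in\mathbb Z}q(\cdot+jL)$.

**Initial data.** Let $F_0$ be a Schwartz probability density. Let $A_0$ be a complex Schwartz function with $\hat A_0$ supported in $[k_1,k_2]\subset(0,\infty)$. Take $f(0,x,v)=F_0(v)$. The fluid is obtained from the state of density one by moving the element at $y$ to $y+a\operatorname{Re}A_0^L(y)$ and giving it velocity $a\operatorname{Im}A_0^L(y)$.

Let $(F,D)$ be the global smooth solution of (QL), constructed in Section 2, with data $F_0$ and $D_0(v)=|\hat A_0(1/v)|^2/(4v)$. Define $A(\tau,y)$ by $A(0)=A_0$ and

$$\partial_\tau\hat A=\frac1{2k^2}\Big(\pi F_v(\tau,1/k)-i\,\mathrm{p.v.}\!\int\frac{F_v(\tau,v)}{v-1/k}\,dv\Big)\hat A. \tag{1.2}$$

Then $D(\tau,v)=|\hat A(\tau,1/v)|^2/(4v)$.

**Theorem 1.** *For every $\tau_0>0$ there are $\eta_0,C>0$ such that, for $\eta\le\eta_0$, system (1.1) has a unique smooth solution on $[0,\tau_0/\eta]$. On this interval, for some translation $x_0(t)$,*

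$$L^{-1/2}\|f(t)-F(\eta t)\|_{L^2(\mathbb T_L\times\mathbb R)}\le Ca,\tag{1.3}$$

$$\sup_x\big|E(t,x)+a\operatorname{Re}\big(e^{-it}A^L(\eta t,x-x_0(t))\big)\big|\le Ca^2.\tag{1.4}$$

The root mean square field has size $\eta^{1/2}\gg a^2$, and the time scale is $\eta^{-1}$. This is the weak turbulence scaling. About $L$ modes are excited, and their resonance overlap parameter, of order $(aL)^{1/2}$, diverges. No smallness or stability is assumed of $F_0$ or $A_0$.

Since $\kappa$ can be arbitrarily small, collisions can be removed from the limit. Suppose that $I=\{D_0>0\}$ is an interval, and put $U_0=D_0/(\pi v^2)$. Let $F_\infty$ be the element of least $L^2$ norm in the closed convex set

$$\mathcal C=\{F_0+(V-U_0)':\ V\in H^1_0(I),\ V\ge0\}.$$

This is the plateau state of [HG]. It equals $F_0$ outside $I$, is nonincreasing on $I$, and is constant on each interval where the minimizing $V$ is positive.

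**Theorem 2.** *Let $\kappa_j\to0$ and $\tau_j\to\infty$, with $\kappa_j\tau_j\to0$. Suppose $\eta_j\to0$ sufficiently fast, and let $f_j$ solve (1.1) with $\nu_j=\kappa_j\eta_j$. Distributions converge below in the normalized norm of (1.3).*

1. *Along a subsequence, $f_j(\tau/\eta_j)$ and the spectra $|\hat A_j(\tau,1/v)|^2/(4v)$ in (1.4) converge, locally uniformly in $\tau$, to a weak solution of (QL) with $\kappa=0$.*
2. *$f_j(\tau_j/\eta_j)$ converges to the plateau $F_\infty$.*
3. *The dissipation satisfies*
$$\frac{2\nu_j}{L_j}\int_0^{\tau_j/\eta_j}\|\partial_vf_j\|_{L^2}^2\,dt\to\|F_0\|_{L^2}^2-\|F_\infty\|_{L^2}^2.$$
*The limit is positive unless $F_0$ is constant on $I$, although $\nu_j\tau_j/\eta_j\to0$.*

**Scope.** The proof needs $\nu>0$, and Theorem 2 gives no rate for $\nu/\eta\to0$. It does not cover $\nu=0$, a warm bulk, or waves with independent random phases.

### 1.3 Method

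A resonant particle receives a kick of size $a$ each time it crosses the packet. Between crossings it travels a distance $L\gg\nu^{-1/3}$, so weak collisions erase its phase. This picture is familiar in physics [FKRB, RW]. The difficulty is to control the feedback on the field over $a^{-2}$ crossings. The amplitude $a$ is above the size $\nu^{1/3}$ at which collisions suppress echoes perturbatively [B].

We use Lagrangian coordinates for the fluid, following Dawson [Da]. The main estimate is a smoothing inequality of Kato type, which bounds the resonant part of the density by the collisional dissipation. It is proved with a test function that propagates *away from the packet on both sides*, and is therefore regular in $v$ where the field is strong. A multiplier of Morawetz type controls the remaining local terms. An explicit corrector absorbs the interaction of the field error with the wake of the packet.

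## 2. The limit system and the proof of Theorem 2

We reduce (QL) to a scalar equation, in the spirit of [IR]. Put $c=\pi v^2$ and $\Phi_0=\int_{-\infty}^vF_0$. The relation

$$\kappa z+U_0(e^{cz}-1)=\Phi-\Phi_0(v)$$

defines a smooth function $z=z(v,\Phi)$. Consider

$$\Phi_\tau=(\kappa+D_0e^{cz(v,\Phi)})\Phi_{vv},\qquad \Phi(0)=\Phi_0.$$

The maximum principle gives $0\le\Phi\le1$. In this range the coefficient is at least $\kappa$ and is bounded together with all its derivatives. Such an equation has a unique global smooth solution, with derivatives bounded on bounded time intervals ([LSU, Ch. V, Theorem 8.1] and Schauder estimates).

Set $F=\Phi_v$ and $D=D_0e^{cz}$. Then $z_\tau=F_v$, so $(F,D)$ solves (QL). Weighted energy estimates for the linear equation for $F$ show that $F$ is Schwartz in $v$. With $U=U_0e^{cz}$,

$$U+\kappa z=U_0+\Phi-\Phi_0.\tag{2.1}$$

**Proof of Theorem 2, assuming Theorem 1.** Choose $\eta_j$ so small that Theorem 1 applies with $(\kappa,\tau_0)=(\kappa_j,\tau_j)$, with $Ca\to0$ and $Ca^2\eta^{-1/2}\to0$. It remains to study (QL) as $\kappa\to0$.

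Uniformly in $\kappa\le1$,

$$0\le F\le\|F_0\|_\infty,\qquad \|F_v\|_{L^1}\le\|F_0'\|_{L^1},\qquad \iint(\kappa+D)F_v^2\le\|F_0\|_{L^2}^2.$$

The second bound is the $L^1$ contraction for $\partial_\tau F_v=\partial_v^2((\kappa+D)F_v)$. The third gives

$$\|\kappa z(\tau)\|_{L^2}^2\le\kappa\tau\|F_0\|_{L^2}^2.\tag{2.2}$$

Considering the sign of $z$ in (2.1) gives

$$U\le\max(U_0,\,U_0+\Phi-\Phi_0)\le U_0+1.\tag{2.3}$$

(1) These bounds control $\Phi_\tau$ in $L^\infty_\tau L^1_v$, and $\int v^2F$ locally in time. Along a subsequence, $F$ therefore converges in $C_{\rm loc}([0,\infty);L^2)$ and $\Phi$ converges locally uniformly.

By (2.1) and (2.2), the limit of $U_0+\Phi-\Phi_0$ is nonnegative and vanishes outside $I$. The function $U$ converges to it uniformly. On compact subsets of $I$ this follows from (2.1) and $z=c^{-1}\log(U/U_0)$; near $\partial I$ it follows from (2.3). Since $F_v$ converges weakly as a measure, we can pass to the limit in $DF_v$.

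(2) We use a comparison argument like that of [HG]. For $0\le V\in C_c^\infty(I)$, put $F_V=F_0+(V-U_0)'$. By (2.1),

$$\int F(F-F_V)=-\int z_\tau(U+\kappa z-V)=-\frac d{d\tau}\int\Big(\frac{U_0(e^{cz}-1)}c+\frac{\kappa z^2}2-Vz\Big).$$

The last integral vanishes at $\tau=0$ and is at least $-C_V$, uniformly in $\kappa$. Since $\|F\|_{L^2}$ decreases,

$$\|F(\tau)\|_{L^2}^2\le\|F_V\|_{L^2}^2+2C_V/\tau.$$

The $F_V$ are dense in $\mathcal C$, so $\limsup\|F(\tau_j)\|_{L^2}\le\|F_\infty\|_{L^2}$. By (2.1)–(2.3), every weak limit of $F(\tau_j)$ lies in $\mathcal C$. Hence $F(\tau_j)\to F_\infty$ strongly.

(3) The limit follows from (2) and the $L^2$ identity for $f_j$. If $F_\infty=F_0$, the minimizer is $V=U_0$, which is positive on $I$. Then $F_0$ is constant on $I$. ∎

## 3. Lagrangian form and notation

Let $X(t,y)$ be the position of the fluid element labelled $y$. Put $J=X_y=1+\sigma$, so that $n_c\circ X=1/J$. Until Section 7.4, $f(t,y,v)$ denotes the original distribution evaluated at $(t,X,X_t+v)$. Since $X_{tt}=E\circ X$, the chain rule turns (1.1) into

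$$\mathcal L_\sigma f=0,\qquad \sigma_{tt}+\sigma=\eta(1+\sigma)(\rho[f]-1),\tag{3.1}$$

where $\mathcal L_\sigma=\mathcal K+\mathcal B_\sigma$ and

$$\mathcal K=\partial_t+v\partial_y-\nu\partial_v^2,\qquad \mathcal B_\sigma=\sigma(\partial_t-\nu\partial_v^2)-\sigma_tv\partial_v.$$

Smooth solutions with $f$ rapidly decreasing in $v$ exist locally and are unique, by the usual iteration on $E$. They continue as long as $J$ stays bounded away from zero. Indeed, $|E|\le CL$, so the stochastic characteristics give rapid decay of $f$ in $v$ and a bound on $\rho[f]$. A bound on $1/J$ then makes $E$ Lipschitz. If $E$ has $m\ge1$ bounded spatial derivatives, so do $X$, the beam density and, by (3.1), $J$. Thus $E$ has $m+1$.

Constants may depend on $F_0,A_0,\kappa,\beta,\tau_0$. The exponent $M$ is arbitrarily large. Put

$$\ell=\eta^{-1/3},\qquad \varepsilon=L^{-1/2},\qquad \delta=a^2L^{1/2}=a^3\eta^{-1/2}.$$

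Writing $\ll$ when the ratio is a positive power of $\eta$, we have

$$\ell\ll L\ll\eta^{-1/2},\qquad \eta\ll a^3,\qquad a^2\ll\eta^{1/2},\qquad a^2L\ll1.\tag{3.2}$$

On the torus, $\langle y\rangle$ is defined using the distance to $0$. Fix a smooth weight $\varpi\ge1$, equal to $1$ for $|v|\le1+2/k_1$ and to $|v|^3$ for large $|v|$. For $m\in\{-1,0,1\}$ set

$$\|h\|_m=\|\varpi h\|_{L^2_yH^m_v},\qquad \|\psi\|_m^*=\|\psi/\varpi\|_{L^2_yH^m_v}.$$

Thus $|\langle h,\psi\rangle|\le\|h\|_m\|\psi\|^*_{-m}$ for $\langle h,\psi\rangle=\iint h\psi\,dy\,dv$. An unadorned norm is that of $L^2(\mathbb T_L)$. Triple bars denote the $L^2$ norm in time, over $[0,t]$, of the corresponding norm.

Let $\mathcal S$ be the space of functions of $(\tau,y,v)$ whose derivatives are all $O(\langle y\rangle^{-M}\langle v\rangle^{-M})$, uniformly in $\tau$. We write $O_{\mathcal S}(r)$ for $r$ times a bounded family in $\mathcal S$, and $O_{\rm loc}(r)$ for a function on the torus bounded by $C_Mr\langle y\rangle^{-M}\langle v\rangle^{-M}$. The same notation is used for functions without the variable $v$.

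## 4. An approximate solution

### 4.1 The free flow

Let $T_r$ be the semigroup generated by $-v\partial_y+\nu\partial_v^2$ on $\mathbb R^2$. Let $K\subset(0,\infty)$ be a compact interval containing $[1/k_2,1/k_1]$ in its interior.

**Lemma 3.** *Let $n\in\{1,2\}$, and let $Q\in\mathcal S$ have $y$-Fourier transform supported in $[nk_1,nk_2]$. Define*

$$G(\tau)=\int_0^\infty e^{inr}T_rQ(\tau-\eta r)\,dr,\qquad G^0=\frac1v\int_{-\infty}^ye^{in(y-z)/v}Q(\tau,z,v)\,dz.$$

*Then $\mathcal K(e^{-int}G(\eta t))=e^{-int}Q(\eta t)$, and the following hold.*

*(a) $G=O_{\mathcal S}(1)+e^{iny/v}B$. The wake amplitude $B$ is supported in $\{0\le y\le L/4,\ v\in K\}$, and all its derivatives are $O(\langle y/\ell\rangle^{-M})$.*

*(b) The product of $G-G^0$ with any Schwartz function of $y$ is $O_{\mathcal S}(\eta)$. Up to $O_{\mathcal S}(\eta)$, $\rho[G]$ is the function with Fourier transform $\int\hat Q/(i(kv-n-i0))\,dv$.*

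*(c) If $q=T_tG(0)$ or $q=T_tQ(0)$, then $|\rho[q]|\lesssim\langle t\rangle^{-M}\langle y\rangle^{-M}$, and for $i+j\le1$,*

$$|\partial_y^i\partial_v^jq|\lesssim\langle t/\ell\rangle^{-M}\langle v\rangle^{-M}\Big(\langle t\rangle^j\langle y-vt\rangle^{-M}+\langle y\rangle^j\langle y/\ell\rangle^{-M}\mathbf 1_{v\in K,\ y\ge vt}\Big).$$

*Proof.* The equation for $G$ is Duhamel's formula. Write $T_rQ(\tau-\eta r)=Q_{[r]}(\tau,y-vr,v)$. The $(y,v)$-Fourier transform of $Q_{[r]}$ is that of $Q(\tau-\eta r)$ multiplied by $\exp(-\nu\int_0^r(\xi-kr')^2dr')$. The integral is at least $k_1^2r^3/12$. Differentiating the multiplier gives, for some $c_0>0$ and all $j\ge0$,

$$\partial_r^jQ_{[r]}=O_{\mathcal S}(\ell^{-j}e^{-c_0\eta r^3}),\qquad \partial_r^j(Q_{[r]}-Q)=O_{\mathcal S}(\eta\langle r\rangle^3).\tag{4.1}$$

Use a partition of unity in $v$, with one piece supported in $K$ and the other away from $[1/k_2,1/k_1]$.

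On the second piece, $|kv-n|\gtrsim\langle v\rangle$ and $\hat G=\int_0^\infty e^{i(n-kv)r}\hat Q_{[r]}\,dr$. Integrate by parts $M$ times. The first boundary term is $\hat Q/(i(kv-n))=\hat G^0$, which also defines $G^0$ smoothly at $v=0$. The other boundary terms are $O_{\mathcal S}(\eta)$. The remainder, with $j$ derivatives in $(k,v)$, is $O(\ell^{j+1-M})$ and decays rapidly in $v$. So $G=G^0+O_{\mathcal S}(\eta)$ on this piece.

On the first piece, the substitution $z=y-vr$ gives

$$G=\frac{e^{iny/v}}v\int_{-\infty}^ye^{-inz/v}Q_{[(y-z)/v]}(\tau,z,v)\,dz.\tag{4.2}$$

By (4.1), the integral and its derivatives are $O(\langle y\rangle^{-M})$ for $y\le1$ and $O(\langle y/\ell\rangle^{-M})$ for $y\ge0$. Cut it off smoothly on $[0,1]$ and on $[L/8,L/4]$. Since $\ell\ll L$, the discarded parts of $G$ are $O_{\mathcal S}(1)$. This proves (a). The second bound in (4.1) proves the first claim of (b).

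The Fourier transform of $\rho[T_rQ(\tau-\eta r)]$ is the full Fourier transform of $Q_{[r]}$ at $(k,kr)$. It is $O(\langle r\rangle^{-M})$ with all derivatives, and it changes by $O(\eta\langle r\rangle^{-M})$ if $Q_{[r]}$ is replaced by $Q$. Integration in $r$ gives all the claims about densities.

Finally, $T_tQ(0)=Q_{[t]}(\eta t,y-vt,v)$, while $e^{int}T_tG(0)$ is the integral defining $G(\eta t)$ restricted to $r\ge t$. On the nonresonant piece, the same integrations by parts give a function $O_{\mathcal S}(e^{-c_0\eta t^3})$ evaluated at $(y-vt,v)$. On the resonant piece we get (4.2) with upper limit $y-vt$. Both satisfy (c). ∎

### 4.2 The construction

Put $\Sigma=\partial_yA$. Extend $F$ and $\Sigma$ smoothly from $[0,\tau_0]$ to functions compactly supported in $\tau$, keeping the support of $\hat\Sigma$ in $[k_1,k_2]$. All profiles below are evaluated at $\tau=\eta t\in[0,\tau_0]$.

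Let $G_1$ be given by Lemma 3 with $n=1$ and $Q_1=-i\Sigma vF_v$. Then

$$G_1^0=-iF_ve^{iy/v}\Gamma,\qquad \Gamma=\int_{-\infty}^ye^{-iz/v}\Sigma\,dz.$$

Define

$$Q_2=\tfrac i2\Sigma\,(G_1^0-v\partial_vG_1^0),\qquad Q_0=\tfrac12\partial_v\big(v\operatorname{Re}(i\bar\Sigma G_1^0)\big).$$

Both belong to $\mathcal S$. The $y$-spectrum of $G_1^0$ lies in $[k_1,k_2]$, so Lemma 3 applies to $Q_2$ with $n=2$ and gives $G_2$. Near $v=0$, $G_1^0$ is $v$ times a function in $\mathcal S$, so $Q_0/v\in\mathcal S$.

Since $\operatorname{Re}(i\bar\Sigma G_1^0)=\frac12F_v\partial_y|\Gamma|^2$,

$$\int Q_0\,dy=\tfrac14\partial_v\big(v|\hat\Sigma(1/v)|^2F_v\big)=\partial_v(DF_v).\tag{4.3}$$

Consequently

$$H=\frac1v\int_0^y\big(Q_0^L-L^{-1}\partial_v(DF_v)\big)\,dz$$

is periodic, and all its derivatives are $O(\langle v\rangle^{-M})$. Lemma 3(b), the identity $\int F_v\,dv=0$ and (1.2) give

$$\rho[G_1]=-2i\partial_\tau\Sigma+O_{\mathcal S}(\eta).\tag{4.4}$$

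Identities (4.3) and (4.4) are the origin of the two equations in (QL).

Set $\sigma_a=a\operatorname{Re}(e^{-it}\Sigma^L)$ and $f_a=F+g_1+g_2+g_{\rm tr}$, where

$$g_1=a\operatorname{Re}(e^{-it}G_1^L),\qquad g_2=a^2\operatorname{Re}(e^{-2it}G_2^L)+a^2H,$$

$$g_{\rm tr}=a\operatorname{Re}\big(T_t[-iA_0F_0'-G_1(0)]\big)^L.$$

On $|y|\le L/2$, periodization changes the functions of Lemma 3 by $O(\eta^M)$, because $\ell\ll L$. We have $|f_a-F|\lesssim a\langle v\rangle^{-M}$. Since $f(0)=F_0(v+a\operatorname{Im}A_0^L)$, also

$$\|f(0)-f_a(0)\|_0\lesssim\delta.\tag{4.5}$$

**The kinetic residual.** Direct computation and Lemma 3(b) give

$$\begin{aligned}\mathcal KF&=\eta\partial_v(DF_v),\qquad \mathcal Kg_{\rm tr}=0,\qquad \mathcal Kg_1+\mathcal B_{\sigma_a}F=O_{\rm loc}(a\eta),\\
\mathcal B_{\sigma_a}g_1&=-a^2\operatorname{Re}(e^{-2it}Q_2^L)-a^2Q_0^L+O_{\rm loc}(a^2\eta),\\
\mathcal Kg_2&=a^2\operatorname{Re}(e^{-2it}Q_2^L)+a^2Q_0^L-\eta\partial_v(DF_v)+O(a^2\eta\langle v\rangle^{-M}).\end{aligned}$$

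The term $\mathcal B_{\sigma_a}g_2$ is localized and contains only the harmonics $\pm1,\pm3$. Hence, for some $Q',Q''=O_{\mathcal S}(1)$,

$$\mathcal L_{\sigma_a}f_a=a^3\operatorname{Re}(e^{-it}Q'+e^{-3it}Q'')^L+\mathcal B_{\sigma_a}g_{\rm tr}+O_{\rm loc}(a\eta)+O(a^2\eta\langle v\rangle^{-M}).\tag{4.6}$$

**The wave residual.** Put

$$P_a=(1+\sigma_a)(\rho[f_a]-1)-\eta^{-1}(\partial_t^2+1)\sigma_a.$$

By (4.4) and Lemma 3(c), $P_a$ is a sum of three kinds of terms:

* a term $O_{\rm loc}(a\langle t\rangle^{-2})$;
* a term $O_{\rm loc}(a^3)$;
* terms $a^2e^{imt}p_m(\eta t,y)$, with $m\in\{0,\pm2\}$ and $p_m,\partial_\tau p_m$ bounded.

Integrating the last kind by parts in time, we find

$$|P_a|\lesssim a,\qquad |||P_a|||+\Big\|\sup_{t\le\tau_0/\eta}\Big|\int_0^te^{it'}P_a\,dt'\Big|\Big\|\lesssim\eta^{-1/2}\delta.\tag{4.7}$$

## 5. An outgoing test function

**Lemma 4.** *For $n\in\{1,3\}$ there is a linear map $w\mapsto\psi=\psi[w]$, from $L^2(\mathbb T_L)$ to functions of $(y,v)$, such that*

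*(a) $\|(-in+v\partial_y)\psi-w\|^*_{-1}\lesssim\eta^{1/2}\|w\|$;*

*(b) $\|\psi\|_{-1}^*+\ell^{-1/2}\|\psi\|_0^*+\eta^{1/2}\|\psi\|_1^*\lesssim\|w\|$;*

*(c) for every $y$, $\ \|\langle v\rangle\psi/\varpi\|_{L^2_v}+\langle y\rangle^{-1}\|v^2\partial_v\psi/\varpi\|_{L^2_v}\lesssim\|w\|$.*

*Proof.* View $w$ as a function on $\mathbb R$ supported in $[-L/2,L/2]$. Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and put

$$\lambda(v)=\ell(|v|/\langle v\rangle)^{3/2},\qquad \theta(v)=1-\chi(v/\eta^{1/2}).$$

For $\alpha\in C_c^\infty(-2,2)$ define

$$W_\alpha[w]=\int_0^ye^{in(y-z)/v}\alpha\Big(\frac{y-z}{\lambda(v)}\Big)w(z)\,dz,\qquad \psi=\frac\theta vW_\chi[w].$$

We use two facts. First, if $\lambda\le\lambda_*$ on a set $\Omega$ of velocities, then for each $y$,

$$\int_\Omega|W_\alpha[w]|^2\frac{dv}{v^2}\lesssim\Big|\int_0^y|w(z)|^2\mathbf 1_{|y-z|\le2\lambda_*}\,dz\Big|.\tag{5.1}$$

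To see this, let $u(r)$ be $w(y-r)$ restricted to the range of the right side. Then $|W_\alpha|$ is bounded by a constant times the Hardy–Littlewood maximal function of $\hat u$ at $-n/v$, whatever the value of $\lambda(v)$. The maximal theorem and Plancherel's theorem give (5.1). Here $w$ may also depend on $y$.

Second, differentiation in $v$ gives, with $\tilde\alpha(r)=r\alpha'(r)$,

$$W_\alpha[(y-z)w]=\tfrac in\,v^2\partial_vW_\alpha[w]+O(|v|)\,W_{\tilde\alpha}[w].\tag{5.2}$$

Below, $|W|$ denotes a finite sum of terms $|W_\alpha[w]|$. On a dyadic block $|v|\sim d\le1$, we have $\lambda\sim\ell d^{3/2}$, and (5.1) gives

$$\iint_{|v|\sim d}|W|^2v^{-2}\,dv\,dy\lesssim\lambda\|w\|^2.\tag{5.3}$$

The same holds on $|v|\ge1$ with $\lambda\sim\ell$. This region is treated as the block $d=1$, using $L^2_v$ norms; the weight $\varpi^{-2}$ absorbs the powers of $v$ that occur there.

*Proof of (c).* By (5.2), $|v^2\partial_v\psi|\lesssim|v|^{-1}|W_\chi[(y-z)w]|+|W|$. On the range of integration, $|y-z|\le\min(|y|,2\ell)$. Thus (5.1) gives (c), even with $\min(\langle y\rangle,\ell)$ in place of $\langle y\rangle$.

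*Proof of (b).* The $L^2$ bound follows from (5.3). Next, $|\partial_v\psi|\lesssim(\lambda v^{-2}+|v|^{-1})|W|/|v|$, and $\psi=0$ for $|v|\le\eta^{1/2}$. Each block contributes at most

$$(\lambda^3d^{-4}+\lambda d^{-2})\|w\|^2\sim(\ell^3d^{1/2}+\ell d^{-1/2})\|w\|^2$$

to the squared norm. The sum is $O(\eta^{-1})\|w\|^2$.

For the $H^{-1}$ bound, the part of the integral with $|y-z|\le1$ is bounded in $L^2$ by (5.1). In the other part write $w=(y-z)\tilde w$. By (5.2), that part of $\psi$ is

$$\tfrac in\partial_v(\theta vW_\chi[\tilde w])+O(|W_\chi[\tilde w]|+|W_{\tilde\chi}[\tilde w]|).$$

Now use (5.1) and $\iint|\tilde w|^2\,dz\,dy\lesssim\|w\|^2$.

*Proof of (a).* We have

$$(-in+v\partial_y)\psi-w=(\theta-1)w+\theta\lambda^{-1}W_{\chi'}[w].$$

The first term is $O(\eta^{1/2}\|w\|)$ in $L^2_yL^1_v$, and $L^1_v\subset H^{-1}_v$. With $\alpha(r)=\chi'(r)/r$, identity (5.2) writes the second term as

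$$\tfrac in\partial_v(\theta v^2\lambda^{-2}W_\alpha[w])+O(|v|\lambda^{-2}|W|).$$

On a block, the function under $\partial_v$ has squared $L^2$ norm at most $d^6\lambda^{-3}\|w\|^2\sim\eta d^{3/2}\|w\|^2$. The remainder has squared $L^2_yL^1_v$ norm at most $d^5\lambda^{-3}\|w\|^2\sim\eta d^{1/2}\|w\|^2$. Summing the norms over the blocks proves (a).

Finally, $\psi$ is supported in $|y|\le L/2+2\ell$, and we periodize it. At most two copies overlap, and only at distance at least $L/4\ge\ell$ from $0$. All the bounds persist. ∎

## 6. The linear estimate

Let $\sigma=\sigma_a+s$ be smooth on $[0,t_*]$, where $t_*\le\tau_0/\eta$. Put $b=e^{it}(s+is_t)$, so that $s=\operatorname{Re}(e^{-it}b)$ and $s_t=\operatorname{Im}(e^{-it}b)$. Assume that $b_*(y)=\sup_{t\le t_*}|b(t,y)|$ satisfies

$$\|b_*\|\le a\eta^{1/2},\qquad b_*\le\tfrac14.\tag{B}$$

In particular, $\|b_*\|_{L^1}\le a^2$ and $\frac12\le J\le2$.

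For $t\le t_*$, with all time norms and suprema taken over $[0,t]$, define

$$[w]=|||w|||+\eta^{-1/2}|||w_t|||+\eta^{-1/4}\sup\|w\|,$$

$$\Theta^2=\sup_y\int_0^t\!\!\int\frac{v^2}{v^2+\varepsilon^2}\varpi^2h^2\,dv\,dt',\qquad N=\sup\|h\|_0+\eta^{1/2}|||h|||_1+a\Theta.$$

Poincaré's inequality gives $\int_{|v|<\varepsilon}h^2\lesssim\int_{\varepsilon<|v|<2\varepsilon}h^2+\varepsilon^2\int h_v^2$. Since $a^2\varepsilon^2=\eta$, it follows that

$$a\,|||\langle y\rangle^{-1}h|||_0\lesssim N.\tag{6.1}$$

**Proposition 5.** *Assume (B). Let $h$ be real, smooth and rapidly decreasing in $v$, with*

$$\mathcal L_\sigma h=\sum_j\operatorname{Re}\big(e^{-in_jt}w_j(t,y)\varphi_j(\eta t,v)\big)+R_1+R_2+R_3,$$

*where $n_j\in\{1,3\}$, and $\varphi_j$ and its first derivatives are bounded by $\langle v\rangle^{-10}$. Put*

$$S=\|h(0)\|_0+\sum_j[w_j]+\int_0^t\|R_1\|_0\,dt'+\eta^{-1/2}|||R_2|||_{-1}+a^{-1}|||\langle y\rangle R_3|||_0.$$

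*Then, for small $\eta$ and every $w$ with $[w]<\infty$,*

$$N\lesssim S,\qquad \Big|\int_0^t\!\!\int e^{\pm it'}w\,\rho[h]\,dy\,dt'\Big|\lesssim[w]\,S.$$

*Proof.* We have $\mathcal L_\sigma=\mathcal X_\sigma-\nu J\partial_v^2$, where the vector field $\mathcal X_\sigma=J\partial_t+v\partial_y-J_tv\partial_v$ is divergence free in $(t,y,v)$. For any multiplier $m$,

$$\frac12\frac d{dt}\langle Jm,h^2\rangle+\nu\langle J\partial_v(mh),h_v\rangle=\frac12\langle\mathcal X_\sigma m,h^2\rangle+\langle\mathcal L_\sigma h,mh\rangle.\tag{6.2}$$

**Step 1: the flux through a point.** Take $m=\vartheta(y)\varpi^2\zeta$. Here $\zeta=v/(v^2+\varepsilon^2)$, and $\vartheta$ is the sawtooth function with slope $-1/L$, a unit jump at $y_0$, and $|\vartheta|\le\frac12$. The term $v\partial_ym$ produces the integral defining $\Theta^2$ at $y_0$, minus a quantity at most $L^{-1}|||h|||_0^2$.

For the other terms use

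$$|\zeta|\le\varepsilon^{-1}(v\zeta)^{1/2}\le\varepsilon^{-1},\qquad |v\zeta'|\le|\zeta|,\qquad |\zeta'|\le\varepsilon^{-2}.$$

After integration in time, they are bounded as follows.

* The boundary and viscous terms are $O(\varepsilon^{-2}N^2)$.
* The term with $\partial_t\sigma_a$ is $O(\varepsilon^{-1}a^{-1}N^2)$, by (6.1).
* The term with $s_t$ is $O(\varepsilon^{-1}\|b_*\|\,\Theta\,|||h|||_0)=O(\varepsilon^{-1}N^2)$.
* The terms with $R_1,R_2,R_3$ are $O(\varepsilon^{-2}SN)$.
* The oscillatory sources contribute $O(\eta^{-1/2}SN\log L)$, because $\|\varpi\varphi_j\zeta\|_{L^1_v}\lesssim\log L$ and $H^1_v\subset L^\infty_v$.

Multiply by $a^2$ and use (3.2). This gives

$$a^2\Theta^2\lesssim\eta|||h|||_0^2+o(1)(N^2+S^2).\tag{6.3}$$

**Step 2: oscillating velocity averages.** Let $n\in\{1,3\}$, and suppose that $\varphi$, $\varphi_\tau$ and $\langle v\rangle\varphi_v$ are bounded. We claim that

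$$\Big|\int_0^t\langle h,e^{-int'}w\,\varphi(\eta t',v)\rangle\,dt'\Big|\lesssim[w](N+S).\tag{6.4}$$

Put $J_a=1+\sigma_a$ and $p=J_av$, and define

$$\Psi(t,y,v)=e^{-int}\varphi(\eta t,v)\,\psi[w(t)](y,p).$$

The dilation $v\mapsto p$ and multiplication by $\varphi$ are bounded in the norms $\|\cdot\|_m^*$. Integration by parts gives

$$\int_0^t\langle h,\mathcal X_\sigma\Psi\rangle=\langle Jh,\Psi\rangle\Big|_0^t+\nu\int_0^t\langle Jh_v,\Psi_v\rangle-\int_0^t\langle\mathcal L_\sigma h,\Psi\rangle.\tag{6.5}$$

Lemma 4(b),(c) and $\ell^{1/2}\eta^{1/4}\le1$ give

$$\sup\|\Psi\|_0^*+|||\Psi|||_{-1}^*+\eta^{1/2}|||\Psi|||_1^*+|||\langle y\rangle^{-1}\Psi|||_0^*\lesssim[w].$$

Since also $|||w_j\varphi_j|||_1\lesssim[w_j]$, the right side of (6.5) is $O([w](N+S))$.

For the left side, the chain rule gives

$$\begin{aligned}e^{int}\mathcal X_{\sigma_a}\Psi={}&\varphi J_a^{-1}(-in+p\partial_y)\psi+\varphi J_a\psi[w_t]+\eta J_a\varphi_\tau\psi\\
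&-in\varphi(J_a-J_a^{-1})\psi+\varphi(\partial_yJ_a)v^2\partial_p\psi-(\partial_tJ_a)v\varphi_v\psi.\end{aligned}$$

The two terms containing $v\partial_p\psi$ have cancelled, which is the purpose of the dilation. Lemma 4(a),(b) handles the first line, and Lemma 4(c) handles the second. The expression therefore equals $\varphi w+e_1+e_2$, with

$$\|e_1\|_{-1}^*\lesssim\eta^{1/2}\|w\|+\|w_t\|,\qquad \|\langle y\rangle e_2\|_0^*\lesssim a\|w\|.$$

Here $e_2$ includes $(J_a^{-1}-1)\varphi w$.

It remains to treat $(\mathcal X_\sigma-\mathcal X_{\sigma_a})\Psi=s\Psi_t-s_tv\Psi_v$. Write $p\partial_p\psi=\partial_p(p\psi)-\psi$ and apply Lemma 4(c) at each $y$. Apply Lemma 4(b) to the term with $\psi[w_t]$. The result is

$$\|s\Psi_t-s_tv\Psi_v\|_{-1}^*\lesssim\|b_*\|\,\|w\|+\|w_t\|,$$

so this term can be included in $e_1$. By the definition of $N$ and (6.1), $e_1$ and $e_2$ contribute $O([w]N)$. This proves (6.4).

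**Step 3: the weighted energy.** Put $\mu=\varpi^2$. On the support of $\mu'$ there is no resonance, so we can define $Z$ by $\hat Z=-\hat\Sigma/(kv-1)$. Set

$$\mu_1=a\,v\mu'\operatorname{Re}(e^{-it}Z^L),\qquad m=\mu+\mu_1.$$

The functions $\mu_1$, $\partial_t\mu_1$ and $\langle v\rangle\partial_v\mu_1$ are $O(a\langle y\rangle^{-2}\mu)$, and they vanish for $|v|\le1$. Moreover,

$$(\partial_t+v\partial_y)\mu_1=v\mu'\big(\partial_t\sigma_a+O(a\eta\langle y\rangle^{-2})\big).$$

The terms of order $a$ in $\mathcal X_\sigma m$ thus cancel, leaving

$$|\mathcal X_\sigma m|\lesssim(a^2\langle y\rangle^{-2}+b_*)\,\mu\,\mathbf 1_{|v|\ge1}.$$

Since $\|b_*\|_{L^1}\le a^2$, this contributes $O(a^2\Theta^2)$ to the time integral of (6.2).

The viscous term is at least $C^{-1}\eta\|h\|_1^2-C\eta\|h\|_0^2$. Pair the oscillatory sources with $\mu h$ using (6.4) for $\varphi=\mu\varphi_j$, and with $\mu_1h$ using (6.1). The $R_i$ contribute $O(SN)$. Together with (6.3), this gives

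$$N^2\lesssim\eta\int_0^t\|h\|_0^2\,dt'+o(1)N^2+S(N+S).$$

Gronwall's inequality gives $N\lesssim S$, since $\eta t\le\tau_0$. The second assertion is (6.4) with $\varphi=1$, together with its complex conjugate. ∎

## 7. Proof of Theorem 1

Let $(f,\sigma)$ solve (3.1), and define $s$ and $b$ as in Section 6. Initially $b(0)=O_{\rm loc}(a\eta)$. We assume (B) on $[0,t_*]$ and improve it.

### 7.1 The wake corrector

Let $g_w=a\operatorname{Re}(e^{i(y/v-t)}B)$ be the wake part of $g_1$, from Lemma 3(a). Multiplying out gives

$$-\mathcal B_sg_w=a\operatorname{Re}\sum_{n\in\{0,2\}}e^{-int}\,b\,e^{i(n-1)y/v}m_n(\eta t,y,v).$$

The $m_n$ are supported in $\{0\le y\le L/4,\ v\in K\}$. They and their $(\tau,v)$-derivatives are $O(\min(\langle y\rangle,\ell))$.

This source is too large for Proposition 5, so we remove it explicitly. For $0\le z\le y\le L/2$, put $\xi=ny-z$ and

$$M_n=\frac{m_n(\eta t,z,v)}v\exp\Big(-\frac\nu{v^5}\int_z^y(ny'-z)^2\,dy'\Big),$$

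$$g_c=a\,\chi(4y/L)\operatorname{Re}\sum_{n\in\{0,2\}}e^{-int}\int_0^yb(t,z)\,e^{i\xi/v}M_n\,dz.$$

Set $g_c=0$ for $-L/2\le y\le0$. Since $|\xi|\ge z$, the amplitude $M_n$ and its $(\tau,v)$-derivatives are $O(\min(\langle\xi\rangle,\langle y\rangle,\ell))$.

For any amplitude $\mathsf M(z,v)$ supported in $v\in K$, and $j\in\{-1,0,1\}$,

$$\Big\|\int b(z)e^{i\xi/v}\mathsf M\,dz\Big\|_{H^j_v}^2\lesssim\int|b(z)|^2\langle\xi\rangle^{2j}\|\mathsf M(z,\cdot)\|_{C^2}^2\,dz.\tag{7.1}$$

For $j=0$, write $\mathsf M(z,v)=\int_0^v\partial_v\mathsf M(z,v')\,dv'$, and use Minkowski's inequality and Plancherel's theorem in the variable $1/v$. For $j=1$, differentiate. For $j=-1$, use $e^{i\xi/v}=(iv^2/\xi)\partial_ve^{i\xi/v}$ where $|\xi|>1$.

Now compute $\mathcal Kg_c$. The endpoint $z=y$ gives exactly $-\mathcal B_sg_w$. The terms $\mp in$ from $\partial_t$ and $v\partial_y$ cancel. So do the terms $\mp\nu\xi^2v^{-4}$ from $v\partial_yM_n$ and $-\nu\partial_v^2e^{i\xi/v}$.

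Each remaining term contains $b_t$, or a factor $O(\eta)$, $O(L^{-1})$ or $O(\nu\langle\xi\rangle)$. By (7.1) and $\eta\ell\le L^{-1}$,

$$\|\mathcal Kg_c+\mathcal B_sg_w\|_{-1}\lesssim aL^{1/2}\big(\|b_t\|+L^{-1}\|b\|\big).$$

At each $y$, (7.1) also gives

$$\|\mathcal B_\sigma g_c\|_{H^{-1}_v}\lesssim a(|\sigma|+|\sigma_t|)\big(\|b_t\|+\min(\langle y\rangle,\ell)\|b\|\big).$$

Use $|\sigma|+|\sigma_t|\lesssim a\langle y\rangle^{-2}+b_*$ and $a^2+a\ell\|b_*\|\lesssim\eta^{1/2}$. The two bounds yield

$$\eta^{-1/2}|||\mathcal L_\sigma g_c+\mathcal B_sg_w|||_{-1}\lesssim[b].\tag{7.2}$$

Finally, (7.1) and (B) give

$$\|g_c\|_0\lesssim a\ell L^{1/2}\|b\|\lesssim\delta,\qquad |\rho[g_c]|\lesssim a\|b\|\le a^2\eta^{1/2}.\tag{7.3}$$

### 7.2 The kinetic error

Put $h=f-f_a-g_c$. Then

$$\mathcal L_\sigma h=-\mathcal L_{\sigma_a}f_a-\mathcal B_s\big(F+(g_1-g_w)+g_2+g_{\rm tr}\big)-(\mathcal L_\sigma g_c+\mathcal B_sg_w).$$

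We show that Proposition 5 applies with $S\lesssim\delta+[b]$. By (4.5) and (7.3), $\|h(0)\|_0\lesssim\delta$. The sources are treated as follows.

1. Expand $Q'$ and $Q''$ in (4.6) in Hermite functions of $y$. The coefficients decrease rapidly in the index and in $v$, while the norms of the periodized Hermite functions grow at most polynomially. This gives oscillatory sources with $\sum[w_j]\lesssim a^3\eta^{-1/2}=\delta$.

2. The term $O_{\rm loc}(a\eta)$ in (4.6) goes into $R_3$ and costs $\eta^{1/2}\le\delta$. The last term of (4.6) goes into $R_1$ and costs $\delta$.

3. We have $\mathcal B_\sigma g_{\rm tr}=-\sigma v\partial_yg_{\rm tr}-\sigma_tv\partial_vg_{\rm tr}$. Lemma 3(c) gives
$$|\mathcal B_{\sigma_a}g_{\rm tr}|\lesssim a^2\big(\langle t/\ell\rangle\langle y\rangle\langle v\rangle\langle vt\rangle\big)^{-M},\qquad \|\mathcal B_sg_{\rm tr}\|_0\lesssim a\ell\|b_*\|\langle t/\ell\rangle^{-2}.$$
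Both terms go into $R_1$, and each costs $a^2\ell^{1/2}\le\delta$.

4. We have $-\mathcal B_sF=\operatorname{Re}(-ie^{-it}b)\,vF_v+O(\eta|b|\langle v\rangle^{-M})$. The first term is an oscillatory source and costs $[b]$. The second goes into $R_2$ and costs $\eta^{1/2}|||b|||$.

5. The term $\mathcal B_s(g_1-g_w)=O_{\rm loc}(a|b|)$ goes into $R_3$ and costs $|||b|||$.

6. Writing $v\partial_vg_2=\partial_v(vg_2)-g_2$ gives $\|\mathcal B_sg_2\|_{-1}\lesssim a^2\|b\|\le\eta^{1/2}\|b\|$. This term and the one in (7.2) go into $R_2$ and cost $[b]$.

Therefore

$$N\lesssim S\lesssim\delta+[b].\tag{7.4}$$

### 7.3 The wave error

The second equation in (3.1) gives

$$b_t=i\eta e^{it}\big(\rho[h]+P'+P_a\big),\qquad P'=\sigma\rho[h]+J\rho[g_c]+s(\rho[f_a]-1).\tag{7.5}$$

By the maximum principle for $f$, we have $|h|\lesssim1$ near $v=0$. Use this for $|v|\le\varepsilon^2$, and the Cauchy–Schwarz inequality elsewhere, to get

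$$\sup_y\|\rho[h](\cdot,y)\|_{L^2(0,t)}\lesssim\eta^{-1/2}L^{-1}+N/a.\tag{7.6}$$

By (B), $|||s\rho[h]|||\lesssim a/L+\eta^{1/2}N$, and $a/L\le\delta$. The term $\sigma_a\rho[h]$ is controlled by (6.1), and $\rho[g_c]$ by (7.3). Hence

$$|||P'|||\lesssim N+\delta+|||b|||.\tag{7.7}$$

Define $Y(t)=\eta^{-1/2}\|\sup_{t'\le t}|b(t')|\,\|$. To bound it, choose a measurable $t(y)\le t$ that maximizes $|\int_0^{t(y)}e^{it'}\rho[h]\,dt'|$. For $\|w_0\|=1$, the function

$$w(t',y)=w_0(y)\min\{1,(t(y)-t')_+\}$$

satisfies $[w]\lesssim\eta^{-1/2}$. It differs from $w_0\mathbf 1_{t'<t(y)}$ by at most $1$ in $L^2_{t,y}$. Proposition 5 and duality give

$$\Big\|\int_0^{t(y)}e^{it'}\rho[h]\,dt'\Big\|\lesssim\eta^{-1/2}S+|||h|||_0\lesssim\eta^{-1/2}S.$$

Integrate (7.5) and use (4.7), (7.4) and (7.7). This yields

$$N+Y\lesssim\delta+[b].$$

On the other hand, the definition of $[b]$, together with (7.5), (4.7) and (7.7), gives

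$$[b]^2\lesssim\delta^2+\eta\int_0^t(N^2+Y^2)\,dt'+\eta^{1/2}(N^2+Y^2).$$

Absorbing the last term and applying Gronwall's inequality, we obtain

$$N+Y\lesssim\delta,\qquad\text{and hence}\qquad \|b_*\|\lesssim a^3\ll a\eta^{1/2}.$$

Moreover, (7.5) and (7.6), with the pointwise bounds in (4.7) and (7.3), give $b_*\lesssim a+L^{-1}$.

Both inequalities in (B) are thus strictly improved for small $\eta$, with constants independent of $t_*$. By continuity and the continuation criterion of Section 3, the solution exists and satisfies these bounds on all of $[0,\tau_0/\eta]$.

### 7.4 Return to the original variables

We have proved that $\|f-F\|_0\lesssim aL^{1/2}$ in Lagrangian variables, and that $\|s\|_{L^1}+\|s_t\|_{L^1}\lesssim a^2$.

Since $\partial_yX_t=\sigma_t$, the oscillation of $X_t$ in $y$ is $O(a)$. The total momentum

$$\int X_t\,dy+\eta\iint(X_t+v)fJ\,dy\,dv$$

is conserved and is initially $O(\eta L)$. Since $\iint|v|fJ\,dy\,dv\lesssim L$, it follows that $|X_t|\lesssim a$. Undoing the change of variables gives (1.3).

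Next,

$$\partial_y(E\circ X)=\sigma_{tt}=-\sigma_a-s+\eta J(\rho[f]-1).$$

The last two terms are $O(a^2)$ in $L^1_y$. The condition $\int(E\circ X)J\,dy=0$ fixes the constant of integration up to $O(a^2+a/L)=O(a^2)$. Thus

$$E(t,X(t,y))=-a\operatorname{Re}\big(e^{-it}A^L(\eta t,y)\big)+O(a^2).$$

Finally, $\|\sigma\|_{L^1}\lesssim a$ gives $X=y+x_0(t)+O(a)$, where $x_0(t)=X(t,0)$. This proves (1.4). ∎
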